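# Almost sure global well-posedness and invariance of the Gibbs measure for the periodic fifth-order KP-I equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fifth-order KP-I equation
$$u_t+\partial_x^5u+\partial_x^{-1}\partial_y^2u+\tfrac12\partial_x(u^2)=0$$
on $\mathbb T^2$. Its Gibbs measure is carried by the anisotropic Sobolev spaces $H^{s,0}$ with $s<0$ and gives no mass to $L^2$. First, we prove that almost every datum generates a global solution, obtained as the limit of the solutions with truncated data, and that the resulting flow preserves the Gibbs measure. Second, we prove that this flow is independent of the regularization and is unique in a natural class of random solutions. On the torus the equation is quasilinear, and global well-posedness was previously known only down to the energy space (Robert, Differential Integral Equations 32 (2019), 679–704), two derivatives above our data.

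## 1. Introduction

We consider the Cauchy problem
$$u_t+\partial_x^5u+\partial_x^{-1}\partial_y^2u+\tfrac12\partial_x(u^2)=0,\tag{1.1}$$
$$u|_{t=0}=u_0,\tag{1.2}$$
on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, for real data of negative regularity with zero mean in $x$. Equation (1.1) is the Kadomtsev–Petviashvili (KP) model for long, weakly transverse waves in which fifth-order dispersion dominates. It conserves the mass $\int u^2$ and the Hamiltonian
$$H(u)=\frac12\int\big[(\partial_x^2u)^2+(\partial_x^{-1}\partial_yu)^2\big]+\frac16\int u^3 .$$

For the third-order KP-II equation, Bourgain [2] proved global well-posedness in $L^2(\mathbb T^2)$, and Herr, Schippa and Tzvetkov [13] carried the local theory slightly below $L^2$. For the third-order KP-I equation, Ionescu, Kenig and Tataru [16] reached the energy space on $\mathbb R^2$.

For (1.1) on $\mathbb R^2$, Saut and Tzvetkov [25] obtained global solutions of finite energy, and Li and Xiao [20] treated all $L^2$ data. Guo, Huo and Fang [12] proved local well-posedness in $H^{s,0}$ for $s\ge-\frac34$. Li, Yan and Zhang [21] lowered this to $s>-\frac98$ and constructed global solutions of infinite mass for $s>-\frac47$. See [18] for later progress on the local problem.

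The periodic theory is much less developed. Saut and Tzvetkov [26] showed that the bilinear estimate in the usual Bourgain spaces fails on $\mathbb T^2$. Global well-posedness in the energy space is due to them on $\mathbb T\times\mathbb R$, to Ionescu and Kenig [15] on $\mathbb R\times\mathbb T$, and to Robert [24] on $\mathbb T^2$. Robert also notes that his argument gives local well-posedness for $s>\frac32$. Kinoshita, Sanwal and Schippa [18] observed that KP-I equations on tori are never semilinear, whatever the order of the dispersion.

The difficulty lies in the resonant function. Let $\phi(k,n)=k^5+n^2/k$. If three frequencies $p_j=(k_j,n_j)$ add up to zero, then
$$\Omega:=\sum_{j=1}^3\phi(p_j)=\frac52k_1k_2k_3(k_1^2+k_2^2+k_3^2)-\frac{(k_1n_2-k_2n_1)^2}{k_1k_2k_3}.\tag{1.3}$$
The two terms can nearly cancel. On the plane this happens on a set of small measure. On the lattice a single nearly resonant interaction costs a full derivative.

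The KP-I sign also makes the quadratic part of $H$ positive. One can therefore ask for dynamics in thermal equilibrium, that is, for a flow preserving the Gibbs measure $e^{-H(u)}du$. This program goes back to Lebowitz, Rose and Speer [19] and Bourgain [3,4]. It has been carried out for the Benjamin–Ono equation by Tzvetkov and Deng [28,9], and for semilinear Schrödinger and wave equations in [4,11,6]. Compactness arguments give weak solutions without uniqueness for many other models [7]. We know of no earlier construction of Gibbs dynamics for a KP equation.

In this paper we construct these dynamics for (1.1). They provide global solutions of infinite mass, as in [21], in a geometry where the fixed point argument is unavailable. We use no local theory at the level of the measure. Instead, we estimate the $L^2$ distance between a regularized Gibbs solution and an arbitrary finite energy solution by means of a modified energy. Every coefficient in this estimate is a function of the Gibbs solution at a single time, so its size is determined by the measure. At regularization scale $N$, the distance grows at most by the factor $\exp(C(\log N)^{7/8})=N^{o(1)}$, while the regularization error is a negative power of $N$.

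Correction terms for energies are a familiar device [8,14]. Random matrix bounds entered this subject in [4] and were developed in [10]; see [5] for their derivation from the matrix Khintchine inequality. Our construction of the measure adapts the known ones for log-correlated fields with a cubic interaction; see [28,22] and the work of Jaffe and Bourgain described in [22].

We now fix notation. The torus carries its normalized measure, $z=(x,y)$, and $\|\cdot\|_q$ is the norm of $L^q(\mathbb T^2)$. Put
$$Z=\{p=(k,n)\in\mathbb Z^2:k\ne0\},\qquad |p|=\max(|k|,|n|^{1/3}),\qquad \omega(p)=k^4+\frac{n^2}{k^2}.$$
The size $|p|$ satisfies the triangle inequality. Let $\mathcal X$ be the space of formal series $\sum_{p\in Z}\hat u(p)e^{ip\cdot z}$ with $\hat u(-p)=\overline{\hat u(p)}$, under coefficientwise convergence. Its subspaces $H^{s,0}$ and $E$ are defined by
$$\|u\|_{H^{s,0}}^2=\sum|k|^{2s}|\hat u(p)|^2,\qquad \|u\|_E^2=\sum\omega(p)|\hat u(p)|^2 .$$
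We write $P_N$ for the projection onto $\{p\in Z:|p|\le N\}$. The letter $N$ denotes a positive integer, and $L,M,R$ denote elements of $\{1,2,4,\dots\}$. We also allow $M=\infty$ where indicated. The notation $L^q_T$ means $L^q(-T,T)$.

Let $\mathcal L=\partial_t+\partial_x^5+\partial_x^{-1}\partial_y^2$. Let $W(t)$ be the linear group, with symbol $e^{-it\phi}$, and let $S(t)$ be Robert's flow of (1.1) on $E$. Define
$$\mathcal N_M(u)=-\tfrac12\partial_xP_M\big[(P_Mu)^2\big],\qquad \mathcal N_\infty(u)=\lim_{M\to\infty}\mathcal N_M(u)\quad\text{in }\mathcal X .$$
A *solution of level $M\le\infty$* is a curve $u\in C(\mathbb R;\mathcal X)$ whose Fourier coefficients are locally absolutely continuous and which satisfies $\mathcal Lu=\mathcal N_M(u)$ for almost every $t$. By a solution of (1.1) we mean a solution of level $\infty$.

Let $\gamma_p$, $k>0$, be independent standard complex Gaussians, and set $\gamma_{-p}=\overline{\gamma_p}$. Let $\mu$ be the law of
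$$\sum_{p\in Z}\omega(p)^{-1/2}\gamma_p\,e^{ip\cdot z}.$$
Put
$$\mathcal M_N(u)=\|P_Nu\|_2^2-\sum_{|p|\le N}\omega(p)^{-1},\qquad V_M(u)=\frac16\int(P_Mu)^3 .$$
Lemma 2.5 shows that these converge $\mu$-almost everywhere, to limits $\mathcal M$ and $V$. It also shows that for every $\kappa>0$ the *Gibbs measure*
$$d\rho_\kappa=Z_\kappa^{-1}\mathbf 1_{\{\mathcal M\le\kappa\}}e^{-V}d\mu$$
can be normalized to a probability measure. Almost every $u$ lies in $H^{s,0}$ for all $s<0$, but not in $L^2$.

Finally, a random solution is called *$\mu$-regular* if for every $T$ there is $d_T<\infty$ with the following property: for each $|t|\le T$, the law of $u(t)$ has a density with respect to $\mu$ whose $L^2(\mu)$ norm is at most $d_T$.

We can now state our results.

**Theorem 1.1** (Global well-posedness and invariance). *There are a set $\Sigma\subset\mathcal X$ of full $\mu$-measure and a group $(\Phi_t)_{t\in\mathbb R}$ of $\mu$-measurable bijections of $\Sigma$ such that the following hold for all $s<0$, $\theta<\frac12$ and $T>0$.*

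1. *For $u_0\in\Sigma$, the curve $u(t)=\Phi_tu_0$ solves (1.1)–(1.2), and*
$$u\in C(\mathbb R;H^{s,0}),\qquad u-W(t)u_0\in C(\mathbb R;H^{\theta,0}).\tag{1.4}$$
2. *For $u_0\in\Sigma$,*
$$\sup_{|t|\le T}\|S(t)P_Nu_0-P_N\Phi_tu_0\|_2=O(N^{-\theta})\qquad(N\to\infty).$$
*In particular, $S(t)P_Nu_0\to\Phi_tu_0$ in $C([-T,T];H^{s,0})$.*
3. *The flow $\Phi_t$ preserves $\rho_\kappa$ for every $\kappa>0$, and it conserves $\mathcal M$ wherever $\mathcal M$ is defined.*

**Remark 1.** The approximations in (2) solve (1.1) itself, with no truncation or renormalization of the nonlinearity. By (3) and the Poincaré recurrence theorem, almost every solution returns arbitrarily close to its datum in $H^{s,0}$ at arbitrarily large times. The theorem is an almost sure statement and does not decide well-posedness for every datum in $L^2(\mathbb T^2)$.

**Theorem 1.2** (Uniqueness).

1. *Every $\mu$-regular solution of (1.1) almost surely satisfies $u(t)=\Phi_tu(0)$ for all $t$.*
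2. *Let $\varrho\ge0$ be a Schwartz function on $\mathbb R^2$ with integral one, and let $\varrho_\varepsilon=\varepsilon^{-2}\varrho(\cdot/\varepsilon)$. For $\mu$-almost every $u_0$, each of the following converges to $\Phi_tu_0$ in $C([-T,T];H^{s,0})$, for all $T>0$ and $s<0$:*

   *(a) the solution of level $M$ with datum $u_0$, as $M\to\infty$;*

   *(b) $S(t)(\varrho_\varepsilon*u_0)$, as $\varepsilon\to0$;*

   *(c) $S(t)\varphi_N$, for any sequence with $\|\varphi_N-P_Nu_0\|_2\le N^{-1/A}$ and $\|\varphi_N\|_E\le N^A$ for some $A\ge1$ and all large $N$.*

**Remark 2.** Radu [23] has constructed infinitely many weak solutions of (1.1) on $\mathbb T^2$ that have zero datum and lie in $C_tH^{s,0}$ for all $s<0$. Uniqueness at this regularity therefore calls for a selection principle. Theorem 1.2 shows that several natural ones select the same solution. Part (1) covers every stationary weak solution with law $\rho_\kappa$.

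The paper is organized in five further sections. Section 2 contains counting estimates and the construction of the measure. Section 3 bounds random bilinear forms on $L^2$. Section 4 proves a bilinear estimate along solutions and deduces the stability lemma. Theorems 1.1 and 1.2 are proved in Sections 5 and 6.

## 2. Preliminaries

This section consists of Lemmas 2.1–2.6. Since $\omega=(k^6+n^2)/k^2$, we have
$$\omega(p)\ge|p|^4,\qquad \sum_n\omega(k,n)^{-1}\sim|k|^{-1},\qquad \#\{p:|p|\le N\}\le CN^4 .\tag{2.1}$$
Consequently $\sum_{|p|\le N}|p|^{-4}\le C\log 2N$, and $\sum_{|p|>N}|p|^{-a}\le C_aN^{4-a}$ for $a>4$.

A *triad* is a triple $(p_1,p_2,p_3)\in Z^3$ with sum zero. For a triad put $K=\max|k_j|$. The largest $|k_j|$ is the sum of the other two, so
$$K\le2|k_ik_j|\quad(i\ne j),\qquad K^2\le2|k_1k_2k_3| .\tag{2.2}$$
Let $\mathcal T_R$ be the set of triads with $R/2<\max|p_j|\le R$. For $\Gamma>0$ write $\chi_\Gamma=\min(1,\Gamma^2/\Omega^2)$.

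The first lemma is a version of the counting arguments in [26,24].

**Lemma 2.1.** *Fix $p_1$ and $k_2$. Then the sum over triads satisfies*
$$\sum_{n_2}\chi_\Gamma\le C\Big(1+\frac{\Gamma}{|k_1|K}\Big).\tag{2.3}$$
*The same holds after any permutation of the indices.*

**Proof.** Let $\eta=n_2-k_2n_1/k_1$ and $\eta_0=|k_2k_3|(\frac52\sum k_j^2)^{1/2}\ge|k_2k_3|K$. By (1.3),
$$|\Omega|=\frac{|k_1|}{|k_2k_3|}\,|\eta^2-\eta_0^2|\ge|k_1|K\,\big||\eta|-\eta_0\big| .$$
Now use $\sum_{n\in\mathbb Z}\min(1,d^2/(n-a)^2)\le C(1+d)$, which holds uniformly in $a\in\mathbb R$. The last assertion follows from the symmetry of $\Omega$. ∎

**Lemma 2.2.** *We have*
$$\sup_{p_3}\sum_{p_1:\,(p_1,p_2,p_3)\in\mathcal T_R}|p_1|^{-4}|p_2|^{-4}\le CR^{-4}\log2R,\tag{2.4}$$
$$\sum_{\mathcal T_R}K^2\chi_R\,|p_i|^{-4}|p_j|^{-4}\le CR^{-1}\log2R\qquad(i\ne j).\tag{2.5}$$

**Proof.** By symmetry take $(i,j)=(1,2)$ and $|p_2|\ge|p_1|$. Then $|p_2|>R/4$, and (2.4) follows by summing in $p_1$. For fixed $p_1$, Lemma 2.1 gives
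$$\sum_{p_2}K^2\chi_R|p_2|^{-4}\le CR^{-4}\sum_{|k_2|\le R}(K^2+RK)\le CR^{-1}.$$
Summing in $p_1$ gives (2.5). ∎

**Lemma 2.3.** *Let $\nu\ge2$. Let $X$ be a Hilbert-valued polynomial of degree at most $d$ in the $\gamma_p$, or an $L^2$ limit of such polynomials. Then*
$$\|X\|_{L^\nu(\mu)}\le\nu^{d/2}\|X\|_{L^2(\mu)},\qquad \mu\big(|X|>a\|X\|_{L^2(\mu)}\big)\le C_de^{-c_da^{2/d}}.\tag{2.6}$$
*If $X(z)$ is a trigonometric polynomial with frequencies $|p|\le N$ and coefficients of this kind, then*
$$\big\|\sup_z|X(z)|\big\|_{L^\nu(\mu)}\le CN^{4/\nu}\nu^{d/2}\sup_z\|X(z)\|_{L^2(\mu)} .\tag{2.7}$$
*Moreover, the component of $\sum a(q_1,\dots,q_d)\hat u(q_1)\cdots\hat u(q_d)$ in the $d$-th Wiener chaos has second moment at most*
$$d!\sum|a|^2|q_1|^{-4}\cdots|q_d|^{-4}.\tag{2.8}$$
*If no two $q_j$ are opposite on the support of $a$, the sum has no other component.*

**Proof.** Estimate (2.6) is Gaussian hypercontractivity, and the last assertions follow from Wick's formula and (2.1); see [17, Chapters 3, 5, 6]. Convolution with a de la Vallée Poussin kernel gives $\sup_z|X|\le CN^{4/\nu}\|X\|_{L^\nu_z}$. Together with Fubini's theorem and (2.6), this proves (2.7). ∎

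**Lemma 2.4.** *For $U_0\in E$, the solution $U(t)=S(t)U_0$ belongs to $C(\mathbb R;E)$ and conserves the mass and $H$. Furthermore, $\partial_x(U^2)\in C(\mathbb R;L^2)$ and*
$$\sup_t\|U(t)\|_E\le C(1+\|U_0\|_E)^3.\tag{2.9}$$

**Proof.** The first sentence is [24, Theorem 1.1], after the substitution $u\mapsto-u(t,-x,y)$. Since $|p|^{-6}$ is summable, the Hausdorff–Young and Hölder inequalities give
$$\|U\|_3\le C\big\||p|\hat U\big\|_{\ell^2}\le C\|U\|_2^{1/2}\|U\|_E^{1/2},\qquad \|U_x\|_3+\|U\|_6\le C\|U\|_E .$$
The second bound shows that $UU_x\in C(\mathbb R;L^2)$. The first gives $|\frac16\int U^3|\le\frac14\|U\|_E^2+C\|U\|_2^6$, so (2.9) follows from the conservation laws. ∎

**Lemma 2.5.** *The sequences $\mathcal M_N$, $V_M$ and $\widehat{\mathcal N_M(u)}(p)$ converge $\mu$-almost everywhere and in $L^2(\mu)$. For $|p|\le L\le M\le\infty$,*
$$\big\|\widehat{\mathcal N_M(u)}(p)-\widehat{\mathcal N_L(u)}(p)\big\|_{L^2(\mu)}\le C|k|L^{-1}.\tag{2.10}$$
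*For $\kappa>0$, the functions $F_M=\mathbf 1_{\{\mathcal M\le\kappa\}}e^{-V_M}$ are bounded in $L^2(\mu)$. They converge almost everywhere and in $L^1(\mu)$ to $F=\mathbf 1_{\{\mathcal M\le\kappa\}}e^{-V}$, and $\int F\,d\mu>0$.*

**Proof.** No two members of a triad are opposite. Hence (2.8) and (2.4) give (2.10). They also give, for $L\le M$,
$$\|V_M-V_L\|_{L^2(\mu)}^2\le C\sum_{R>L}R^{-4}\log2R\le CL^{-3}.\tag{2.11}$$
Here we take $p_3$ to be the largest frequency and use $\sum_{R/2<|p_3|\le R}|p_3|^{-4}\le C$. These bounds are summable over dyadic scales, so the convergence also holds almost everywhere.

Next, $\mathcal M_N=2\sum_{k>0,\,|p|\le N}(|\gamma_p|^2-1)/\omega(p)$ is a sum of independent centered variables with summable variances. It therefore converges. The limit has mean zero, so $\mu(\mathcal M\le\kappa)>0$. For $a\ge0$ we have
$$\mathbb E\,e^{-a(|\gamma_p|^2-1)}=\frac{e^a}{1+a}\le e^{a^2/2}.$$
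Thus $\mathbb E\,e^{-a(\mathcal M-\mathcal M_L)}\le e^{Ca^2L^{-4}}$, and optimizing in $a$ yields
$$\mu(\mathcal M-\mathcal M_L<-1)\le e^{-c_0L^4}.\tag{2.12}$$

Now let $a$ be large, choose $L\sim a^{2/5}$, and put $L'=\min(L,M)$. If $\mathcal M\le\kappa$ and $\mathcal M-\mathcal M_L\ge-1$, then $\|P_Lu\|_2^2\le C\log L+\kappa+1$. In that case
$$|V_{L'}|\le CL^2\|P_Lu\|_2^3\le a/2 .$$
By (2.6), (2.11) and (2.12), uniformly in $M$,
$$\mu(\mathcal M\le\kappa,\ |V_M|>a)\le e^{-c_0L^4}+Ce^{-c_0(aL^{3/2})^{2/3}}\le Ce^{-c_1a^{16/15}} .$$
So $F_M$ is bounded in $L^2(\mu)$. Convergence in $L^1(\mu)$ follows by uniform integrability. ∎

**Lemma 2.6.** *Let $T,\nu\ge1$. If $u$ is $\mu$-regular and $X\ge0$ is measurable on $\mathcal X$, then*
$$\mathbb E\int_{-T}^TX(u(t))^\nu dt\le2Td_T\|X\|_{L^{2\nu}(\mu)}^\nu .\tag{2.13}$$
*If $\psi$ is absolutely continuous on $[-T,T]$ and $0<\tau\le1$, then*
$$\sup_{|t|\le T}|\psi(t)|\le\tau^{-1/\nu}\big(\|\psi\|_{L^\nu_T}+\tau\|\psi'\|_{L^\nu_T}\big).\tag{2.14}$$

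**Proof.** Estimate (2.13) is the Cauchy–Schwarz inequality at each time. For (2.14), take an interval $I\subset[-T,T]$ of length $\tau$ containing $t$. Then $|\psi(t)|\le\tau^{-1}\int_I|\psi|+\int_I|\psi'|$, and Hölder's inequality applies. ∎

## 3. $L^2$-bilinear estimates

Fix $A\ge1$. Constants in this section depend only on $A$. Let $N$ be large and $M\le\infty$. Let $m$ be a multiplier on $Z$ satisfying
$$m(-p)=\overline{m(p)},\qquad |m|\le1,\qquad |m(p)-1|\le\frac{A|p|}{N},\qquad m(p)=0\ \text{ for }|p|>\min(M,N^A).\tag{3.1}$$
The main example is $m(D)=P_N$ with $N\le M$. Put
$$\lambda=\log N,\qquad N_*=N^{3A},\qquad P_*=P_{N_*},\qquad \Gamma=\lambda^{3/2}+\lambda^{-1/4}|k_1k_2k_3| .$$
By (2.2),
$$K^2\le2\lambda^{1/4}\Gamma.\tag{3.2}$$

All triads in this section are restricted to $|p_1|,|p_2|\le N_*$. For a function $a$ on these triads, define
$$\Lambda_a(h;f,g)=\sum a\,\hat f(p_1)\hat g(p_2)\hat h(p_3).$$
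Let $\|\Lambda_a(h)\|$ be its norm as a bilinear form in $(f,g)\in L^2\times L^2$. We need the following two forms:
$$\mathcal A=\Lambda_a\ \text{ with }a=ik_3\mathbf 1_{|\Omega|\le\Gamma},\qquad\qquad \mathcal B=\Lambda_a\ \text{ with }a=\frac{k_3}{\Omega}\mathbf 1_{|\Omega|>\Gamma}.$$
Both are symmetric in $f,g$ and real on real arguments.

**Lemma 3.1.** *Suppose that $\sup_{p_1}\sum_{p_2}|a|^2\le\sigma^2$ and $\sup_{p_2}\sum_{p_1}|a|^2\le\sigma^2$. Let $h$ be a centered Gaussian element of $\mathcal X$ such that $\mathbb E(\int h\varphi)^2\le\|\varphi\|_2^2$ for all real trigonometric polynomials $\varphi$. Then*
$$\big(\mathbb E\|\Lambda_a(h)\|^{2\lambda}\big)^{1/(2\lambda)}\le C\lambda^{1/2}\sigma .$$

**Proof.** Only $P_{2N_*}h$ matters. Its covariance is dominated by that of the white noise $\zeta=\sum_{|p|\le2N_*}\gamma_pe^{ip\cdot z}$. Hence $\zeta$ has the law of $P_{2N_*}h+h'$, with $h'$ an independent centered Gaussian. By Jensen's inequality we may assume $h=\zeta$.

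The matrix of $\Lambda_a(\zeta)$ has size at most $CN_*^4$ and equals $\sum_q\gamma_qB_q$, where $B_q$ has entries $a\mathbf 1_{p_1+p_2+q=0}$. Each $B_q$ has at most one nonzero entry in each row and each column. Therefore $\sum B_qB_q^*$ and $\sum B_q^*B_q$ are diagonal, with entries at most $\sigma^2$.

Split the sum according to the sign of the first coordinate of $q$, and into real and imaginary parts of $\gamma_q$. This gives four series with independent real Gaussian coefficients. We apply [27, Theorem 1.5] to each. That theorem states that for independent standard real Gaussians $\xi_q$ and $d\times d$ matrices with $\|\sum B_qB_q^*\|\le\sigma^2$ and $\|\sum B_q^*B_q\|\le\sigma^2$,
$$\mathbb P\Big(\Big\|\sum\xi_qB_q\Big\|\ge t\Big)\le2d\,e^{-t^2/(2\sigma^2)} .$$
Since $\log d\le C\lambda$, integration in $t$ proves the lemma. ∎

**Lemma 3.2.** *For $u\in\mathcal X$ put $w=m(D)u$ and $\dot w=m(D)\mathcal N_M(u)$. There is a measurable function $\Xi=\Xi(u)\ge1$ with $\|\Xi\|_{L^{2\lambda}(\mu)}\le C$ such that, for all $f,g\in L^2(\mathbb T^2)$,*
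$$\|w\|_\infty\le\lambda\,\Xi,\tag{3.3}$$
$$|\mathcal A(w;f,g)|+|\mathcal B(\dot w;f,g)|\le\lambda^{7/8}\,\Xi\,\|f\|_2\|g\|_2,\tag{3.4}$$
$$|\mathcal B(w;f,g)|+|\mathcal B(w;\partial_xf,g)|\le\lambda^{-1/8}\,\Xi\,\|f\|_2\|g\|_2,\tag{3.5}$$
$$|\mathcal B(w;\partial_xf,g)|\le\lambda^{2}\,\Xi\,\min\big(\|f\|_{H^{-1,0}},\|f\|_1\big)\|g\|_2 .\tag{3.6}$$

**Proof.** Put $\nu=2\lambda$. It suffices to bound the $L^\nu(\mu)$ norm of the best constant in each inequality. Estimate (3.3) follows from (2.7), because $\mathbb E\,w(z)^2\le C\lambda$. In (I) and (II) we apply Lemma 3.1 to white noise and include the factor $m(p_3)\omega(p_3)^{-1/2}$ in the symbol.

(I) *The form $\mathcal A(w)$.* Fix $p_1$ and $k_3$. Then
$$\frac{\Gamma}{|k_1|K}\le\frac{\lambda^{3/2}}{|k_3|}+\lambda^{-1/4}|k_3| .$$
We bound the sum over $n_3$ in two ways: by the second part of (2.1), and by Lemma 2.1 together with $\omega(p_3)\ge k_3^4$. This gives
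$$\sum_{n_3}\frac{k_3^2}{\omega(p_3)}\mathbf 1_{|\Omega|\le\Gamma}\le C\min\Big(|k_3|,\frac{\lambda^{3/2}}{|k_3|^3}\Big)+\frac{C}{k_3^2}+\frac{C\lambda^{-1/4}}{|k_3|}.$$
Sum over $|k_3|\le N^A$, splitting the first term at $|k_3|=\lambda^{3/8}$. The result is $\sigma^2\le C\lambda^{3/4}$. Lemma 3.1 now bounds $\|\mathcal A(w)\|$ by $C\lambda^{7/8}$ in $L^\nu(\mu)$.

(II) *The form $\mathcal B(w)$ with derivatives.* For $j=1,2$ let
$$a_j=\frac{K^j}{|k_3||\Omega|}\mathbf 1_{|\Omega|>\Gamma}.$$
For fixed $p_1$ and $k_3$, Lemma 2.1, (2.2) and (3.2) give
$$\sum_{n_2}\frac{K^2}{\Omega^2}\mathbf 1_{|\Omega|>\Gamma}\le C\Big(\frac{K^2}{\Gamma^2}+\frac{K}{|k_1|\Gamma}\Big)\le C\,\frac{\lambda^{1/4}+|k_3|}{\Gamma}.$$
Thus
$$\sum_{p_2}a_j^2\le C\sum_{0<|k_3|\le2N_*}\frac{K^{2j-2}}{\Gamma}\Big(\frac{\lambda^{1/4}}{k_3^2}+\frac1{|k_3|}\Big).$$
For $j=1$ the first term contributes at most $C\lambda^{-5/4}$. In the second term, use $\Gamma\ge\lambda^{3/2}$ when $|k_3|\le\lambda$, and $\Gamma\ge\frac12\lambda^{-1/4}k_3^2$ otherwise. Its contribution is at most $C\lambda^{-3/2}\log\lambda$. For $j=2$ use (3.2). We obtain
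$$\sup_{p_1}\sum_{p_2}a_1^2\le C\lambda^{-5/4},\qquad \sup_{p_1}\sum_{p_2}a_2^2\le C\lambda^{5/4}.\tag{3.7}$$
By symmetry the same bounds hold with $p_1$ and $p_2$ exchanged.

The symbols of $\mathcal B(w;f,g)$ and $\mathcal B(w;\partial_xf,g)$ are bounded in modulus by $a_1$. Lemma 3.1 therefore gives (3.5). The symbol of $\mathcal B(w;\partial_x^2f,g)$ is bounded by $a_2$. This gives the $H^{-1,0}$ part of (3.6), even with $\lambda^{9/8}$ in place of $\lambda^2$.

(III) *The $L^1$ part of (3.6).* Write
$$\mathcal B(w;\partial_xf,g)=\int f(z)\sum_{p_2}J(z,p_2)\hat g(p_2)\,dz,\qquad J(z,p_2)=\sum_{p_1}\frac{ik_1k_3}{\Omega}\mathbf 1_{|\Omega|>\Gamma}\,\hat w(p_3)e^{-ip_1\cdot z}.$$
We must bound $\sup_z\|J(z,\cdot)\|_{\ell^2}$. The coefficients $\hat w(p_3)$ are orthogonal in $L^2(\mu)$. Apply Lemma 2.1 with $p_3$ and $k_1$ fixed, and then sum over $n_3$ by (2.1):
$$\mathbb E\|J(z,\cdot)\|_{\ell^2}^2\le C\sum_{k_1,k_3}|k_3|\Big(\frac{K^2}{\Gamma^2}+\frac{K}{|k_3|\Gamma}\Big)\le C\lambda^{1/2}\sum_{k_1,k_3}\frac{K}{|k_1k_2k_3|}\le C\lambda^{5/2}.$$
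In the last step, $K/|k_1k_2k_3|$ is the reciprocal of the product of the two smaller $|k_j|$. By (2.7), the supremum has $L^\nu(\mu)$ norm at most $C\lambda^{7/4}$.

(IV) *The form $\mathcal B(\dot w)$.* By Lemma 2.5 and Fatou's lemma we may assume $M<\infty$. We use Gaussian decoupling. The seminorm $\Psi(h)=\|\mathcal B(\partial_xm(D)h)\|$ vanishes on constants. Let $u'$ be an independent copy of $u$. The function $\mathbb E(P_Mu')^2$ is constant, and $(u\pm u')/\sqrt2$ are independent with law $\mu$. Jensen's inequality gives
$$\mathbb E\,\Psi\big((P_Mu)^2\big)^\nu\le\mathbb E\,\Psi\big((P_Mu)^2-(P_Mu')^2\big)^\nu=2^\nu\,\mathbb E\,\Psi(P_Mu\,P_Mu')^\nu .$$
With $\Delta_L=P_L-P_{L/2}$ and $P_{1/2}=0$, decompose
$$P_Mu\,P_Mu'=\sum_{L\le M}\Delta_Lu\,P_Lu'+\sum_{L\le M}\Delta_Lu'\,P_{L/2}u .$$
We treat the first sum by conditioning on $u'$. The second is treated in the same way by conditioning on $u$. Put
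$$h=\partial_x^2m(D)\sum_{L\le M}\Delta_Lu\,P_Lu',\qquad Y=\sup_L\min(1,N^A/L)\,\|P_Lu'\|_\infty .$$
Given $u'$, the field $h$ is a centered Gaussian. The fields $\Delta_Lu$ are independent, and the covariance of $\Delta_Lu$ is at most $16L^{-4}$ times the identity. Hence
$$\mathbb E\Big[\Big(\int h\varphi\Big)^2\,\Big|\,u'\Big]\le C\sum_LL^{-4}\|P_Lu'\|_\infty^2\sum_{|p|\le\min(2L,N^A)}|p|^4|\hat\varphi(p)|^2\le CY^2\|\varphi\|_2^2 .$$
For the last inequality, note that $\|P_Lu'\|_\infty\le2YL/|p|$ in the range of summation, and sum over $L\ge|p|/2$.

As a form in $h$, $\mathcal B(\partial_x^{-1}h)$ has a symbol of modulus $|\Omega|^{-1}\mathbf 1_{|\Omega|>\Gamma}\le a_1$. By Lemma 3.1 and (3.7), its norm is bounded in $L^\nu$ by $C\lambda^{-1/8}\|Y\|_{L^\nu}$.

It remains to estimate $Y$. By (2.7),
$$\big\|\,\|P_Lu'\|_\infty\big\|_{L^\nu}\le CL^{4/\nu}(\nu\log2L)^{1/2}\le C\lambda\max(1,L/N^A)^{1/2}.$$
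Therefore
$$\mathbb EY^\nu\le(C\lambda)^\nu\sum_L\min(1,N^A/L)^{\nu/2}\le(C\lambda)^{\nu+1}.$$
So $\|Y\|_{L^\nu}\le C\lambda$, which proves the remaining part of (3.4). ∎

## 4. Bilinear estimates and stability

Lemma 4.1 removes the derivative from a quadratic source term. Lemma 4.2 combines it with Lemma 3.2 and is the main step of the paper.

For a function $c$ on triads, write
$$Q_c(f,g)=\sum c\,\hat f(p_1)\hat g(p_2)\,e^{-ip_3\cdot z}.$$

**Lemma 4.1.** *Let $c$ be supported in $\mathcal T_R$ and symmetric in $p_1,p_2$, with $|c|\le1$ and $c(-p_1,-p_2,-p_3)=\overline{c(p_1,p_2,p_3)}$. Let $u$ be a $\mu$-regular solution of level $M\le\infty$, and let $G=Q_c(u,u)$. Then*
$$\partial_xG=\mathcal Lb+r,\tag{4.1}$$
*where $b$ and $r$ are real and contain only frequencies $-p_3$ arising from the support of $c$. For $T\ge1$, the quantity*
$$\Theta=\|b\|_{L^\infty_TL^2}+\|b_x\|_{L^2_TL^\infty}+\|r\|_{L^2_TL^2}+\|G\|_{L^2_TH^{-1,0}}\tag{4.2}$$
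*satisfies*
$$(\mathbb E\,\Theta^\nu)^{1/\nu}\le CR^{-1/2+\epsilon}$$
*for all $1\le\nu<\infty$ and $\epsilon>0$. The constant depends only on $\nu,\epsilon,T,d_T$.*

**Proof.** Put $\beta=k_3c\,\Omega^{-1}\mathbf 1_{|\Omega|>R}$, and define
$$b=Q_\beta(u,u),\qquad r=\partial_xQ_{c\mathbf 1_{|\Omega|\le R}}(u,u)-2Q_\beta(u,\mathcal N_M(u)).$$
Since $\mathcal Lb=Q_{-i\Omega\beta}(u,u)+2Q_\beta(u,\mathcal Lu)$, identity (4.1) holds.

At each time, $b$, $r$ and $G$ are functions of $u(t)$. We first estimate these functions under $\mu$. Note that $R^2|\beta|^2\le K^2\chi_R$. By (2.8) and (2.5),
$$\sup_z\mathbb E|b_x(z)|^2+\mathbb E\big\|\partial_xQ_{c\mathbf 1_{|\Omega|\le R}}(u,u)\big\|_2^2\le CR^{-1}\log2R .$$
By (2.8) and (2.4),
$$\mathbb E\|G\|_{H^{-1,0}}^2\le CR^{-4}\log2R\sum_{|p_3|\le R}k_3^{-2}\le CR^{-1}\log2R .$$

For the cubic term we may assume $M<\infty$, by Lemma 2.5. The coefficient of $Q_\beta(u,\mathcal N_M(u))$ at $-p_3$ is
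$$-\frac i2\sum_{p_1}\beta k_2\,\hat u(p_1)\sum_{q+q'=p_2}\hat u(q)\hat u(q'),$$
where $|p_2|,|q|,|q'|\le M$. Summing (2.4) over dyadic scales gives
$$\sum_{q+q'=p_2}|q|^{-4}|q'|^{-4}\le C|p_2|^{-4}\log(2|p_2|).$$
So the component in the third chaos has second moment at most
$$C\log2R\sum_{p_1}K^2\chi_R|p_1|^{-4}|p_2|^{-4}.$$
Because $q+q'\ne0$, the only possible pairings are $q=-p_1$ and $q'=-p_1$. The component in the first chaos is therefore bounded in modulus by $|\hat u(p_3)|\sum_{p_1}|\beta k_2||p_1|^{-4}$. By the Cauchy–Schwarz inequality, its second moment is at most
$$C\log2R\sum_{p_1}K^2\chi_R|p_1|^{-4}|p_3|^{-4}.$$
Summing both bounds over $p_3$ with (2.5), we obtain $\mathbb E\|r\|_2^2\le CR^{-1}\log^22R$.

Let $X=\|b_x\|_\infty+\|r\|_2+\|G\|_{H^{-1,0}}$ and $\nu\ge2$. Lemma 2.3 and (2.13) give
$$\big(\mathbb E\|X(u(t))\|_{L^\nu_T}^\nu\big)^{1/\nu}\le CR^{-1/2+2/\nu}\log2R .$$
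This controls the last three terms in (4.2). For the first term, let $\psi(t)=\|b(t)\|_2$. Then $\psi\le X$, and (4.1) gives $|\psi'|\le R^2X$. By (2.14) with $\tau=R^{-2}$,
$$\sup_{|t|\le T}\psi\le2R^{2/\nu}\|X\|_{L^\nu_T}.$$
The lemma follows for large $\nu$, and hence for all $\nu$. ∎

**Lemma 4.2.** *Let $A,T\ge1$ and $0<\theta<\frac12$. Let $u$ be a $\mu$-regular solution of level $M\le\infty$, let $m$ satisfy (3.1), and put $w=m(D)u$. For $N\ge N_0$ the following holds outside an event of probability at most $CN^{-2}$. For every $|t_0|\le T$ and every $U_0\in E$ with*
$$\|U_0\|_E\le N^A,\qquad \|U_0-w(t_0)\|_2\le N^{-1/A},$$
*we have*
$$\sup_{|t|\le T}\|S(t-t_0)U_0-w(t)\|_2\le e^{C(\log N)^{7/8}}\big(\|U_0-w(t_0)\|_2+N^{-\theta}\big).\tag{4.3}$$
*Here $N_0$ and $C$ depend only on $A,T,\theta,d_T$.*

**Proof.** We keep the notation of Section 3 and put $\delta=N^{-\theta}$.

(I) *The exceptional event.* The function $w$ satisfies
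$$\mathcal Lw=\dot w=-\tfrac12\partial_x(w^2)+\partial_xG,\qquad G=\sum_RQ_{c\mathbf 1_{\mathcal T_R}}(u,u),$$
where
$$c=\tfrac12\big(m(p_1)m(p_2)-m(-p_3)\big)\mathbf 1_{|p_1|,|p_2|\le M}.$$
By (3.1), $|c|\le C\min(1,R/N)$ on $\mathcal T_R$, and $c=0$ when $|p_3|>2N^A$. Apply Lemma 4.1 to each piece and sum over $R$. We obtain trigonometric polynomials $b,r$ with $\partial_xG=\mathcal Lb+r$, for which the quantity (4.2) satisfies
$$(\mathbb E\,\Theta^\nu)^{1/\nu}\le C\sum_R\min(1,R/N)R^{-1/2+\epsilon}\le CN^{-1/2+\epsilon}.$$
Choose $\epsilon<\frac12-\theta$, and then choose $\nu$ large. By Markov's inequality, $\Theta>\lambda^{-2}\delta$ has probability at most $CN^{-2}$.

By Lemma 3.2 and (2.13), $\mathbb E\|\Xi(u(t))\|_{L^\lambda_T}^\lambda\le2Td_TC_1^\lambda$. So $\|\Xi\|_{L^\lambda_T}>e^2C_1$ has probability at most $2Td_Te^{-2\lambda}=2Td_TN^{-2}$.

We discard these two events, which do not depend on $t_0$ or $U_0$. From now on
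$$\Theta\le\lambda^{-2}\delta,\qquad \|\Xi\|_{L^\lambda_T}\le C,\tag{4.4}$$
and the argument is deterministic.

(II) *The correction is small at all times.* Differentiating the finite sum that defines $\mathcal B$, we find, for time-dependent $f,g\in\mathcal X$,
$$\begin{aligned}\frac d{dt}\mathcal B(w;f,g)={}&-\int w_x\,P_*f\,P_*g+\mathcal A(w;f,g)+\mathcal B(\dot w;f,g)\\&+\mathcal B(w;\mathcal Lf,g)+\mathcal B(w;f,\mathcal Lg).\end{aligned}\tag{4.5}$$
Take for $f,g$ linear solutions of unit $L^2$ norm, and put $\psi=\mathcal B(w;f,g)$. Bernstein's inequality gives $\|w_x\|_\infty\le N^A\|w\|_\infty$. By Lemma 3.2,
$$|\psi|\le\lambda^{-1/8}\Xi,\qquad |\psi'|\le2N^A\lambda\,\Xi .$$
Now (2.14), with $\nu=\lambda$ and $\tau=N^{-2A}$, gives $\sup|\psi|\le C\lambda^{-1/8}$. Hence, for large $N$ and real $f,g$,
$$|\mathcal B(w(t);f,g)|\le\tfrac14\|f\|_2\|g\|_2\qquad(|t|\le T).\tag{4.6}$$

(III) *The modified energy.* Let $U=S(t-t_0)U_0$ and $v=U-w$. Then
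$$\mathcal Lv=-\partial_x\big(wv+\tfrac12v^2+G\big),\qquad \mathcal L(v+b)=-\partial_x\big(wv+\tfrac12v^2\big)-r .$$
By Lemma 2.4 the right-hand sides belong to $L^1_TL^2$, which justifies the following computation. Since $\int v\,\partial_x(v^2)=0$,
$$\frac d{dt}\|v+b\|_2^2=-\int w_xv^2+\int b_x(2wv+v^2)-2\int r(v+b).$$
Define
$$I=\|v+b\|_2^2-\mathcal B(w;v,v)+2\delta^2 .$$
By (4.4) and (4.6),
$$\tfrac14\big(\|v\|_2^2+\delta^2\big)\le I\le4\big(\|v\|_2^2+\delta^2\big).\tag{4.7}$$
By (4.5), $I'=I_1+I_2+I_3+I_4$, where
$$\begin{aligned}I_1&=-\int w_x\big(v^2-(P_*v)^2\big),& I_2&=-\mathcal A(w;v,v)-\mathcal B(\dot w;v,v),\\ I_3&=\mathcal B\big(w;\partial_x(2wv+v^2+2G),v\big),& I_4&=\int b_x(2wv+v^2)-2\int r(v+b).\end{aligned}$$

Put $X=\|b_x\|_\infty+\|r\|_2+\|G\|_{H^{-1,0}}+N^{-1}$. Then $\|X\|_{L^2_T}\le C\lambda^{-2}\delta$. By (2.1) and (2.9),
$$\|(1-P_*)v\|_2=\|(1-P_*)U\|_2\le N_*^{-2}\|U\|_E\le CN^{-3A}.$$
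Together with $\|w_x\|_\infty\le N^A\lambda\Xi$, this gives
$$|I_1|\le C\lambda\,\Xi X\|v\|_2 .$$
By (3.4),
$$|I_2|\le\lambda^{7/8}\Xi\|v\|_2^2 .$$
In $I_3$ we use (3.5) and (3.3) for $wv$, the $L^1$ bound in (3.6) for $v^2$, and the $H^{-1,0}$ bound in (3.6) for $G$:
$$|I_3|\le2\lambda^{7/8}\Xi^2\|v\|_2^2+\lambda^2\Xi\|v\|_2^3+2\lambda^2\Xi X\|v\|_2 .$$
Finally,
$$|I_4|\le X\big(2\lambda\Xi\|v\|_2+\|v\|_2^2+2\|v\|_2+2\delta\big).$$

Consider an interval containing $t_0$ on which $\|v\|_2\le\lambda^{-2}$. There these bounds and (4.7) yield
$$|I'|\le C\big(\lambda^{7/8}\Xi^2+\lambda^2\delta^{-1}\Xi X\big)\,I .$$
By (4.4) and Hölder's inequality, the coefficient has integral at most $C\lambda^{7/8}$ over $[-T,T]$. Gronwall's inequality gives the bound in (4.3) on this interval.

For large $N$, the right-hand side of (4.3) is at most
$$e^{C\lambda^{7/8}}\big(e^{-\lambda/A}+e^{-\theta\lambda}\big)<\tfrac12\lambda^{-2}.$$
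By continuity of $\|v(t)\|_2$, the interval extends to all of $[-T,T]$. ∎

**Remark 3.** A growth rate of order $\log N$ would cost a power of $N$ increasing with $T$. The threshold $\Gamma$ is chosen so that both the resonant term and the derivative of the correction have rate $o(\log N)$. This is why arbitrary time intervals can be treated in one step.

## 5. Proof of Theorem 1.1

We first derive the properties shared by all $\mu$-regular solutions, and then construct such a solution. Since $k^2\omega(p)\le2|p|^6$,
$$\|P_Nu\|_E\le2N^3\|u\|_{H^{-1,0}} .\tag{5.1}$$

Call a solution $u$ of (1.1) *good* if, for all $s<0$, $\theta<\frac12$ and $T>0$, it satisfies (1.4) with $u_0=u(0)$, and
$$\sup_{|t_0|,|t|\le T}\|S(t-t_0)P_Nu(t_0)-P_Nu(t)\|_2=O(N^{-\theta}).\tag{5.2}$$

**Lemma 5.1.** *A $\mu$-regular solution of (1.1) is almost surely good.*

**Proof.** It is enough to treat countably many $s$, $\theta\in(0,\frac12)$ and $T$. Apply Lemma 4.1 with $c=-\frac12\mathbf 1_{\mathcal T_R}$, and denote the resulting objects by $G_R,b_R,r_R,\Theta_R$. Then $\sum_RR^\theta\Theta_R$ has finite expectation, so it is almost surely finite. In particular, $\mathcal N_\infty(u)=\sum_R\partial_xG_R$ in $L^2_TH^{-2,0}$. Duhamel's formula gives
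$$u(t)-W(t)u(0)=\sum_R\Big[b_R(t)-W(t)b_R(0)+\int_0^tW(t-t')r_R(t')\,dt'\Big].$$
The term with index $R$ has norm at most $CR^\theta\Theta_R$ in $C([-T,T];H^{\theta,0})$. Since $u(0)\in H^{s,0}$ almost surely, (1.4) follows.

By (1.4) and (5.1), almost surely $\sup_{|t_0|\le T}\|P_Nu(t_0)\|_E\le N^4$ for large $N$. Apply Lemma 4.2 with $m(D)=P_N$, $A=4$, $U_0=P_Nu(t_0)$, and an exponent in $(\theta,\frac12)$. The Borel–Cantelli lemma gives (5.2). ∎

We now prove Theorem 1.1.

(I) *The truncated flows.* Let $M<\infty$. In the equation $\mathcal Lu=\mathcal N_M(u)$, the modes with $|p|>M$ rotate. The remaining modes solve
$$\partial_tu=-\partial_xP_M\nabla H(u)$$
on the finite-dimensional space $P_M\mathcal X$. As $\partial_x$ is skew, this vector field is divergence free and conserves $H$. It also conserves the mass. Hence every $u_0\in\mathcal X$ has a unique global solution $u^M$ of level $M$, and $\mathcal M$ is conserved along it.

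Fix $\kappa>0$, and let $\rho_{\kappa,M}$ be the probability measure proportional to $F_M\,d\mu$. It is invariant, by Liouville's theorem and the rotation invariance of the $\gamma_p$. By Lemma 2.5, $u^M$ is $\mu$-regular on the probability space $(\mathcal X,\rho_{\kappa,M})$, with $d_T$ independent of $M$.

(II) *Convergence.* Fix $T\ge1$. Apply Lemma 4.2 to $u^M$ with $A=4$, $\theta=\frac25$ and $m(D)=P_N$, once for $N=M$ and once for $N=M/2$. Let $\mathcal E_M$ be the union of the two exceptional sets. Summing over large dyadic $M$, we have
$$\int\sum_M\mathbf 1_{\mathcal E_M}F_M\,d\mu<\infty .$$
Almost everywhere on $\{\mathcal M\le\kappa\}$ we have $F_M\to F>0$. So almost every $u_0$ in this set belongs to only finitely many $\mathcal E_M$.

For such $u_0$ and large dyadic $N$, (5.1) allows us to take $U_0=P_Nu_0$ in (4.3). Thus $P_Nu^N$ and $P_Nu^{2N}$ are both close to the same function $S(t)P_Nu_0$, and
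$$\sup_{|t|\le T}\|P_N(u^{2N}-u^N)\|_2\le N^{-1/3}.$$
By telescoping, $u^M$ converges to a limit $u$, and for large $M$
$$\sup_{|t|\le T}\|P_M(u-u^M)\|_2\le CM^{-1/3}.\tag{5.3}$$
Letting $\kappa$ and $T$ run through the positive integers, we get $u^M\to u$ in $C(\mathbb R;\mathcal X)$ for $\mu$-almost every $u_0$.

(III) *Invariance.* For bounded continuous $\Psi$ on $\mathcal X$,
$$\int\Psi(u^M(t))F_M\,d\mu=\int\Psi F_M\,d\mu .$$
Let $M\to\infty$, using (II) and the convergence $F_M\to F$ in $L^1(\mu)$. It follows that $u(t)$ has law $\rho_\kappa$ whenever $u_0$ does.

(IV) *The limit solves (1.1).* Fix $p$ and $T$. For $|p|\le L\le M$, write
$$\begin{aligned}\mathcal N_M(u^M)-\mathcal N_\infty(u)={}&\big[\mathcal N_M(u^M)-\mathcal N_L(u^M)\big]+\big[\mathcal N_L(u^M)-\mathcal N_L(u)\big]\\&+\big[\mathcal N_L(u)-\mathcal N_\infty(u)\big].\end{aligned}$$
Consider the $L^1_T$ norm of the $p$-th coefficient of each bracket. By (2.10) and (2.13), the first has $\rho_{\kappa,M}$-expectation at most $C_pL^{-1}$. By (III), the third has $\rho_\kappa$-expectation at most $C_pL^{-1}$. For fixed $L$, the second tends to zero almost surely as $M\to\infty$.

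Since $\rho_{\kappa,M}\to\rho_\kappa$ in total variation, we may let $M\to\infty$ and then $L\to\infty$. This shows that the $p$-th coefficient of the left-hand side tends to zero in $L^1_T$, in $\rho_\kappa$-probability. We can therefore pass to the limit in Duhamel's formula for each coefficient. Thus $u$ is a $\mu$-regular solution of (1.1) on $(\mathcal X,\rho_\kappa)$, for every $\kappa$.

(V) *The flow.* Let $\Sigma$ be the set of initial values of good solutions. By (IV) and Lemma 5.1, it has full $\mu$-measure. By (5.2) with $t_0=0$, a good solution is determined by its initial value. Denote it by $\Phi_tu_0$.

Every time translate of a good solution is good. Hence $\Phi_t\Sigma=\Sigma$ and $\Phi_{t+t'}=\Phi_t\Phi_{t'}$. Assertions (1) and (2) hold by the definition of a good solution. Almost everywhere, $\Phi_tu_0$ equals the limit found in (II). So $\Phi_t$ is $\mu$-measurable, and it preserves $\rho_\kappa$ by (III).

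Finally, $S(t)$ conserves the mass and $\|P_Nu_0\|_2\le N^{1/4}\|u_0\|_{H^{-1/4,0}}$. By (5.2) with $\theta=\frac13$,
$$|\mathcal M_N(\Phi_tu_0)-\mathcal M_N(u_0)|=\big|\|P_N\Phi_tu_0\|_2^2-\|S(t)P_Nu_0\|_2^2\big|=O(N^{-1/12}).$$
Thus $\mathcal M$ is conserved, and Theorem 1.1 is proved. ∎

## 6. Proof of Theorem 1.2

Part (1) follows from Lemma 5.1, because a good solution is determined by its initial value.

For part (2), put $u(t)=\Phi_tu_0$. This is a $\mu$-regular solution on $(\mathcal X,\rho_\kappa)$. A statement that holds $\rho_\kappa$-almost surely for every integer $\kappa\ge1$ holds $\mu$-almost everywhere.

(a) We have
$$(1-P_M)(u-u^M)=(1-P_M)\big(u-W(t)u_0\big).$$
This tends to zero in $C([-T,T];L^2)$, by (1.4). Together with (5.3), it shows that $u-u^M\to0$ in $C([-T,T];L^2)$.

(b) Convolution with $\varrho_\varepsilon$ is the multiplier $\hat\varrho(\varepsilon p)$, where $\hat\varrho(\zeta)=\int_{\mathbb R^2}\varrho(z)e^{-i\zeta\cdot z}dz$. Put
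$$m_N(p)=\hat\varrho(N^{-3}p)\,\mathbf 1_{|p|\le N^4}.$$
The Euclidean length of $p$ lies between $|p|$ and $2|p|^3$. Hence
$$|m_N(p)-1|\le C\min(1,|p|^3/N^3)\le C|p|/N .$$
So $m_N$ satisfies (3.1) with $M=\infty$ and some $A\ge10$ depending on $\varrho$. By the Borel–Cantelli lemma, the conclusion of Lemma 4.2 holds almost surely for $m_N$, with $\theta=\frac25$, for all large $N$.

Given $\varepsilon$, choose $N$ with $(N+1)^{-3}<\varepsilon\le N^{-3}$. For $|p|\le N^4$, the boundedness of $\zeta\cdot\nabla\hat\varrho(\zeta)$ gives $|\hat\varrho(\varepsilon p)-m_N(p)|\le C/N$. For $|p|>N^4$, we have $|\hat\varrho(\varepsilon p)|\le C(\varepsilon|p|)^{-1}\le C|p|^{-1/4}$. In both cases the difference is at most $CN^{-1/2}|k|^{-1/8}$. Therefore
$$\|\varrho_\varepsilon*u_0-m_N(D)u_0\|_2\le CN^{-1/2}\|u_0\|_{H^{-1/8,0}} .$$
Also,
$$\|\varrho_\varepsilon*u_0\|_E\le C\varepsilon^{-3}\|u_0\|_{H^{-1,0}}\le CN^9\|u_0\|_{H^{-1,0}} .$$
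For small $\varepsilon$ we may thus take $U_0=\varrho_\varepsilon*u_0$ in Lemma 4.2. This gives
$$\sup_{|t|\le T}\|S(t)(\varrho_\varepsilon*u_0)-m_N(D)u(t)\|_2\le N^{-1/3}.$$
Since $u\in C(\mathbb R;H^{s,0})$ and $m_N\to1$ boundedly, $m_N(D)u\to u$ in $C([-T,T];H^{s,0})$. This proves (b).

(c) Increasing $A$ weakens the hypotheses, so we may take $A$ to be an integer. Almost surely, for all integers $A,T\ge1$, the conclusion of Lemma 4.2 holds with $m(D)=P_N$ and $\theta=\frac25$ for all large $N$. The exceptional set does not depend on the sequence $\varphi_N$. Taking $U_0=\varphi_N$, we obtain
$$\sup_{|t|\le T}\|S(t)\varphi_N-P_Nu(t)\|_2\le e^{C(\log N)^{7/8}}\big(N^{-1/A}+N^{-2/5}\big)\longrightarrow0 .$$
Since $P_Nu\to u$ in $C([-T,T];H^{s,0})$, Theorem 1.2 is proved. ∎
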